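\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\DD}{\mathcal D}
\newcommand{\II}{\mathcal I}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\var}{var}

\begin{document}

\title[Subspaces and isomorphs of $c_0$ and $\ell_1$]{The complexity of the classes of subspaces\\ and isomorphs of $c_0$ and $\ell_1$}
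\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kurka proved that the class of Banach spaces embeddable into $c_0$ is complete analytic, and later that the isomorphism class of $c_0$ is complete analytic. We show that both statements hold already among the isometric preduals of $\ell_1$. We then settle the two corresponding problems for $\ell_1$, which have opposite answers. The class of spaces embeddable into $\ell_1$ is complete analytic, but the isomorphism class of $\ell_1$ is Borel. The class of spaces isomorphic to a complemented subspace of $L_1$ is Borel as well.
\end{abstract}

\maketitle

\section{Introduction}

Banach spaces are real, subspaces are closed, operators are bounded and linear, and $L_1=L_1[0,1]$. The symbol $\simeq$ denotes isomorphism. Let $\SB$ be the standard Borel space of subspaces of $C[0,1]$, with the Effros Borel structure. For a separable space $Z$ put
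\[
\Sub(Z)=\{X\in\SB: X\text{ embeds isomorphically into }Z\},\qquad
\Iso(Z)=\{X\in\SB:X\simeq Z\}.
\]
These sets are analytic, because embeddability and isomorphism are analytic relations \cite{Bo}.

\subsection*{Previous results}
Kurka \cite[Theorem 1.2]{K1} proved that $\Sub(c_0)$ is complete analytic. The strongest later improvement known to me is also due to Kurka \cite{K2}: $\Iso(c_0)$ is complete analytic. Building on \cite{AGM}, he constructed a Borel family of $\LL_\infty$-spaces each of which is either isomorphic to $c_0$ or contains no copy of $c_0$. Spaces of the second kind cannot be renormed as isometric preduals of $\ell_1$, since such preduals contain $c_0$ \cite{Z}. Kurka also showed that $\Sub(c_0\oplus W)$ and $\Iso(c_0\oplus W)$ are not Borel for several kinds of separable $W$, including those not containing $c_0$ \cite[Theorem 1.2]{K2}.

In the other direction, Godefroy \cite{G} proved that $\Iso(\ell_p)$ is Borel for $1<p<\infty$. The case $p=1$ is recorded as open in the introduction of \cite{K2}. I know of no earlier result deciding whether $\Iso(\ell_1)$ or $\Sub(\ell_1)$ is Borel.

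\subsection*{New results}
Identify $2^\N$ with the power set of $\N=\{1,2,\dots\}$. Let $\KK$ be the Polish space of compact subsets of $2^\N$. By a theorem of Hurewicz \cite[27.4]{Ke}, the set
\[
\mathcal H=\{M\in\KK: M\text{ contains an infinite set}\}
\]
is complete analytic. Our first theorem strengthens both of Kurka's theorems on $c_0$.

\begin{thmx}\label{A}
There is a Borel map $M\mapsto Y_M$ from $\KK$ to $\SB$ such that $Y_M^*$ is \emph{isometric} to $\ell_1$ for every $M$, and:
\begin{enumerate}
\item if $M\in\mathcal H$, then $Y_M\simeq c_0$;
\item if $M\notin\mathcal H$, then $Y_M$ does not embed into $c_0$.
\end{enumerate}
Thus $\Sub(c_0)$ and $\Iso(c_0)$ are complete analytic already among the isometric preduals of $\ell_1$.
\end{thmx}

It follows that $\Sub(c_0\oplus W)$ and $\Iso(c_0\oplus W)$ are complete analytic for every separable $W$ not containing $c_0$ (Corollary~\ref{sum}). The same construction extends the theorem of \cite{K1} to $\ell_1$.

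\begin{thmx}\label{B}
There is a Borel map $M\mapsto X_M$ from $\KK$ to $\SB$ such that every $X_M$ is isometric to a subspace of $L_1$, and:
\begin{enumerate}
\item if $M\in\mathcal H$, then $X_M$ embeds into $\ell_1$;
\item if $M\notin\mathcal H$, then $X_M$ does not embed into the dual of any subspace of $c_0$.
\end{enumerate}
Hence $\Sub(\ell_1)$ is complete analytic. So is $\Sub(Z)$ whenever $Z$ contains $\ell_1$ and embeds into the dual of a subspace of $c_0$, for instance when $Z$ is any infinite-dimensional subspace of $\ell_1$.
\end{thmx}

For $c_0$, the result on subspaces could be upgraded to the isomorphism class. For $\ell_1$ this is impossible.

\begin{thmx}\label{C}
The class $\Iso(\ell_1)$ is Borel. The class $\CC$ of spaces isomorphic to a complemented subspace of $L_1$ is also Borel.
\end{thmx}

Together with \cite{G,K2}, this shows that among $c_0$ and the spaces $\ell_p$, $1\le p<\infty$, only $c_0$ has a non-Borel isomorphism class.

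Theorem~\ref{C} rests on a structural result that applies to every $\LL_1$-space. Let $J_X:X\to X^{**}$ be the canonical embedding, let $\Sigma X=X^{**}/J_XX$, and let $\Sigma^m$ be the $m$-th iterate of $\Sigma$.

\begin{thmx}\label{D}
Suppose that $J_X=\Phi i$, where $i:X\to L_1(\mu)$ and $\Phi:L_1(\mu)\to X^{**}$ satisfy $\|i\|\le1$ and $\|\Phi\|\le\lambda$. Then $\Sigma^mX$ is complemented in its bidual for every integer $m>\lambda$.
\end{thmx}

Sections \ref{s:chain}--\ref{s:B} prove Theorems \ref{A} and \ref{B}. Sections \ref{s:D} and \ref{s:C} are independent of them and prove Theorems \ref{D} and \ref{C}.

\subsection*{Borrowed ideas}
The reduction from $\mathcal H$, with an infinite member of $M$ providing a blocking, comes from \cite{K1}. Convex combinations that are uniformly small on $M$, in the spirit of Pt\'ak's lemma, are used in \cite{K2}. The spaces $Y_M$ are given by representing matrices in the sense of Lazar and Lindenstrauss \cite{LL}. Products of independent heavy-tailed random variables, as in Section~\ref{s:B}, were used by Bourgain and Rosenthal \cite{BR}, following an idea of J.~W.~Roberts.

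We obtain Borel maps into $\SB$ from the following lemma, and identify a space with the isometric copy that it provides.

\begin{lemma}[{\cite[Lemma 2.4]{K1}}]\label{code}
Let $\Xi$ be a standard Borel space. For $\xi\in\Xi$, let $(x_k^\xi)_k$ have dense linear span in a Banach space $X_\xi$. Suppose that $\xi\mapsto\|\sum_{k\le n}t_kx_k^\xi\|$ is Borel for all $n$ and all real $t_1,\dots,t_n$. Then there is a Borel map $\Xi\to\SB$ whose value at $\xi$ is isometric to $X_\xi$.
\end{lemma}

\section{A Markov chain attached to a compact family}\label{s:chain}

Fix positive integers $N_1,N_2,\dots$. Put $\Gamma_n=\{n\}\times\{1,\dots,N_n\}$ and $\Gamma=\bigcup_n\Gamma_n$. The \emph{rank} of $\gamma\in\Gamma_n$ is $|\gamma|=n$. Let $\mathcal P$ be the countable set of finitely supported probability vectors on $\Gamma$ with rational entries. For $b\in\mathcal P$ and vectors $(y_\gamma)_{\gamma\in\Gamma}$, write $y(b)=\sum_\gamma b(\gamma)y_\gamma$.

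Fix a sequence $(b_n)$ in $\mathcal P\cup\{0\}$ in which every element occurs infinitely often and $b_n$ is supported on ranks less than $n$. In particular $b_1=0$.

Given $M\in\KK$, let $M'$ be the union of $M$ and the Schreier family $\{\emptyset\}\cup\{A\ne\emptyset:\#A\le\min A\}$. Then $M'$ is compact, and it contains an infinite set if and only if $M$ does.

We define recursively vectors $c_n\in\{b_n,0\}$ and continuous functions $h_n:2^\N\to[0,\infty)$. Call $b\in\mathcal P$ \emph{accepted} if
\[
\sum_\gamma b(\gamma)h_{|\gamma|}(A)\le1\qquad\text{for all }A\in M'.
\]
For $b=b_n$ this condition involves only $h_1,\dots,h_{n-1}$. Put $c_n=b_n$ if $b_n\in\mathcal P$ is accepted, and $c_n=0$ otherwise. Then put
\[
h_n(A)=\sum_\gamma c_n(\gamma)\Big(\one_{\{A\cap[|\gamma|,n)\ne\emptyset\}}+h_{|\gamma|}(A)\Big).
\]
The definition has the following consequences.
\begin{itemize}
\item $0\le h_n\le2$ on $M'$.
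\item Every accepted $b$, and also $0$, equals $c_n$ for infinitely many $n$.
\item For each $n$, the map $M\mapsto(c_1,\dots,c_n)$ has finite range and is Borel. This follows by induction, since $\{M:h\le1\text{ on }M'\}$ is closed for every continuous $h$.
\end{itemize}

Consider the Markov chain on $\Gamma$ that steps from $\gamma$ to $\gamma'$ with probability $c_{|\gamma|}(\gamma')$, and stops at $\gamma$ if $c_{|\gamma|}=0$. Ranks strictly decrease along the chain. Say that a step $\gamma\to\gamma'$ \emph{crosses} $A$ if $A\cap[|\gamma'|,|\gamma|)\neq\emptyset$. Then $h_{|\gamma|}(A)$ is the expected number of steps crossing $A$ when the chain starts at $\gamma$.

\begin{lemma}\label{upper}
Let $x_*$ and $x_\gamma$, $\gamma\in\Gamma$, lie in the unit ball of a Banach space. Put $u_n=x(c_n)$ if $c_n\ne0$, and $u_n=x_*$ otherwise. Let $P_a$, $a\in\N$, be operators on this space such that
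\[
P_ax_*=x_*,\qquad P_ax_\gamma=x_\gamma\ \ (|\gamma|\le a),\qquad P_ax_\gamma=P_au_{|\gamma|}\ \ (|\gamma|>a).
\]
Let $a_1<\dots<a_r$ belong to a set $A\in M'$, and put $a_0=0$ and $P_0=0$. Then the seminorm
\[
v(x)=\sum_{k=1}^r\|(P_{a_k}-P_{a_{k-1}})x\|
\]
satisfies $v(x_\gamma)\le7$ for all $\gamma$, and $v(u_n)\le 7$ for all $n$.
\end{lemma}

\begin{proof}
Run the chain from $\gamma$. For $a\in\N$ let $z_a=x_{\gamma'}$, where $\gamma'$ is the first visited state of rank at most $a$. Let $z_a=x_*$ if there is no such state. Induction on $|\gamma|$ gives $P_ax_\gamma=\E z_a$.

If $k\ge2$ and $z_{a_k}\ne z_{a_{k-1}}$, then the chain visits a state with rank in $(a_{k-1},a_k]$. The last such state is either terminal or followed by a step crossing $A$. So the number of such $k$ is at most one more than the number of steps crossing $A$. Therefore
\[
v(x_\gamma)\le\E\Big(\|z_{a_1}\|+\sum_{k=2}^r\|z_{a_k}-z_{a_{k-1}}\|\Big)\le1+2\big(1+h_{|\gamma|}(A)\big)\le7.
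\]
The bound for $u_n$ follows from convexity and $v(x_*)\le1$.
\end{proof}

We need a well-known property of subspaces $E\subset c_0$. If $w\in E^*$ and $(z_j)$ is weak$^*$ null in $E^*$, then
\begin{equation}\label{add}
\|w+z_j\|-\|w\|-\|z_j\|\longrightarrow0.
\end{equation}
To see this, extend $w+z_j$ to $f_j\in\ell_1$ with the same norm. Along any subsequence on which $f_j$ converges coordinatewise to some $f$, we have $f|_E=w$ and
\[
\|f_j\|=\|f\|+\|f_j-f\|+o(1)\ge\|w\|+\|z_j\|+o(1).
\]
The reverse inequality is the triangle inequality.

\begin{lemma}\label{growth}
Let $M\notin\mathcal H$, let $E$ be a subspace of $c_0$, and let $\eta>0$. No bounded family $(y_\gamma)_{\gamma\in\Gamma}$ in $E^*$ has the following property:
\begin{itemize}
\item[(G)] for every accepted $b$ there is $\gamma$ with $c_{|\gamma|}=b$ and $\|y_\gamma\|\ge\|y(b)\|+\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
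Suppose that $(y_\gamma)$ is bounded and satisfies (G). Let $\ell(\gamma)$ be the least rank of a state that the chain started at $\gamma$ visits with positive probability. Then $h_{|\gamma|}(A)=0$ whenever $A\subset[1,\ell(\gamma))$. The function $\ell$ is unbounded, because $c_n=0$ infinitely often. Put
\[
s=\lim_{N\to\infty}\ \sup\{\|y_\gamma\|:\ell(\gamma)>N\}.
\]
Fix $N$ for which this supremum is less than $s+\eta/2$. Choose distinct $\gamma_j$ with $N<\ell(\gamma_j)\to\infty$ and $\|y_{\gamma_j}\|\to s$.

After passing to a subsequence, $y_{\gamma_j}=y+z_j$, where $(z_j)$ is weak$^*$ null and $\|z_j\|\to t$. By \eqref{add}, $s=\|y\|+t$. Also $\|w+\alpha z_j\|\to\|w\|+\alpha t$, uniformly for $\alpha\in[0,1]$ and $w$ in any norm-compact set. Choosing a further subsequence term by term, with summable errors, we arrange that
\[
\Big\|y+\sum_{j\le k}\alpha_jz_j\Big\|\ge\|y\|+t\sum_{j\le k}\alpha_j-\frac\eta2
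\qquad(k\in\N,\ \alpha_j\in[0,1]).
\]
Thus every convex combination of the $y_{\gamma_j}$ has norm at least $s-\eta/2$.

All members of $M'$ are finite, so $h_{|\gamma_j|}\to0$ pointwise on $M'$. These functions are bounded by $2$ on $M'$, so they tend to $0$ weakly in $C(M')$. By Mazur's theorem, some convex combination $\sum_j\alpha_jh_{|\gamma_j|}$ with rational coefficients is at most $1$ on $M'$. Hence $b=\sum_j\alpha_j\one_{\{\gamma_j\}}$ is accepted. Take $\gamma$ as in (G). Then $\ell(\gamma)>N$ and $\|y_\gamma\|\ge s+\eta/2$. This contradicts the choice of $N$.
\end{proof}

\section{Isometric preduals of $\ell_1$}\label{s:A}

\begin{proof}[Proof of Theorem~\ref{A}]
Take $N_n=1$ and identify $\Gamma$ with $\N$, so that $c_n\in\ell_1$. Let $(e_n)$ be the unit vectors of $\ell_1$, and put $d_n=e_n-c_n$. Then $1\le\|d_n\|\le2$ and $\spn\{d_1,\dots,d_a\}=\spn\{e_1,\dots,e_a\}$.

Define $P_a$ on finitely supported vectors by $P_ad_n=d_n$ for $n\le a$ and $P_ad_n=0$ for $n>a$. Then $P_ae_n=e_n$ for $n\le a$, and $P_ae_n=P_ac_n$ for $n>a$. By induction $\|P_ae_n\|\le1$ for all $n$, so $\|P_a\|\le1$. Thus $(d_n)$ is a monotone basis of $\ell_1$. Lemma~\ref{upper} applies with $x_n=e_n$ and $x_*=0$.

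Let $Y_M\subset\ell_\infty$ be the closed span of the biorthogonal functionals $d_n^*$. They form a monotone basis of $Y_M$. If $f\in\spn\{d_n^*:a'<n\le a\}$, then $f=f\circ P_a$ and $f(e_n)=0$ for $n\le a'$. Hence
\begin{equation}\label{block}
\|f\|=\max_{a'<n\le a}|f(e_n)|.
\end{equation}
So this span is isometric to $\ell_\infty^{a-a'}$. Formula \eqref{block} also shows that $\|\sum_{n\le a}t_nd_n^*\|$ depends on $M$ only through $c_1,\dots,c_a$. By Lemma~\ref{code}, $M\mapsto Y_M$ is Borel.

Let $a_1<\dots<a_r$ belong to a member of $M'$, let $a_0=0$, and let $f_k\in\spn\{d_n^*:a_{k-1}<n\le a_k\}$. We have $f_k(e_n)=f_k((P_{a_k}-P_{a_{k-1}})e_n)$ for every $n$. So monotonicity and Lemma~\ref{upper} give
\begin{equation}\label{czero}
\tfrac12\max_k\|f_k\|\le\Big\|\sum_{k=1}^rf_k\Big\|\le7\max_k\|f_k\|.
\end{equation}

\emph{The dual space.} Since $(d_n)$ is monotone, the canonical map $\ell_1\to Y_M^*$ is an isometry onto the closed span of the coefficient functionals of $(d_n^*)$. Since $M'$ contains the Schreier family, \eqref{czero} shows that any $r$ successive normalized blocks supported beyond $r$ have a sum of norm at most $7$. Therefore every normalized block sequence is weakly null. So $(d_n^*)$ is shrinking, and $Y_M^*=\ell_1$ isometrically.

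\emph{The case $M\in\mathcal H$.} Apply \eqref{czero} to an infinite set $\{a_1<a_2<\cdots\}\in M$. It shows that $Y_M$ is isomorphic to the $c_0$-sum of the spaces $\ell_\infty^{a_k-a_{k-1}}$, which is $c_0$.

\emph{The case $M\notin\mathcal H$.} Suppose that $Y_M\simeq E\subset c_0$. Then there is a weak$^*$ continuous operator $V:\ell_1=Y_M^*\to E^*$ with $\|Vx\|\ge\|x\|$ for all $x$. Put $y_n=Ve_n$. If $b$ is accepted, then $y_n=y(b)+Vd_n$ for the infinitely many $n$ with $c_n=b$. The sequence $(Vd_n)$ is weak$^*$ null, and $\|Vd_n\|\ge1$. By \eqref{add}, property (G) holds with $\eta=1/2$. This contradicts Lemma~\ref{growth}.
\end{proof}

\begin{corollary}\label{sum}
If $W$ is separable and does not contain $c_0$, then $\Sub(c_0\oplus W)$ and $\Iso(c_0\oplus W)$ are complete analytic.
\end{corollary}

\begin{proof}
The map $M\mapsto Y_M\oplus W$ is Borel by Lemma~\ref{code}, and it sends $\mathcal H$ into $\Iso(c_0\oplus W)$. It remains to show that $M\in\mathcal H$ whenever there is an embedding $(U,K):Y_M\to c_0\oplus W$.

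Every separable isometric $L_1$-predual is a quotient of $C(2^\N)$ \cite{JZ}. Every operator from $C(2^\N)$ to a space not containing $c_0$ is weakly compact \cite{P}. So $K$ is weakly compact. Since $Y_M^*$ has the Schur property, $K^*$ and hence $K$ are compact. Thus $U$ has closed range and finite-dimensional kernel. Therefore $Y_M$ embeds into $c_0$, and $M\in\mathcal H$.
\end{proof}

\section{Subspaces of $\ell_1$}\label{s:B}

In this section, norms of random variables are $L_1$-norms. The next lemma is a version of the building block of \cite{BR}.

\begin{lemma}\label{needle}
Let $0<\delta\le1/2$. For every sufficiently large $N$ there are nonnegative random variables $g_1,\dots,g_N$ of mean $1$, on a standard probability space, such that:
\begin{enumerate}
\item[(a)] $\|g_i-g_j\|\ge1$ for $i\ne j$;
\item[(b)] $\|N^{-1}\sum_ig_i-\one\|\le\delta$;
\item[(c)] every $f\in\spn\{\one,g_1,\dots,g_N\}$ can be written as $f=\beta\one+s$, where $\int_{B^c}|s|\le\delta\|s\|$ for some event $B$ with $\Prob(B)\le\delta$.
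\end{enumerate}
\end{lemma}

\begin{proof}
Let $1<p\le3/2$. Let $\xi_1,\xi_2,\dots$ be independent, with $\Prob(\xi_i>t)=t^{-p}$ for $t\ge1$. Their mean is $m_p=p/(p-1)$. Put $g_i=\xi_i/m_p$ and $R=1/\delta$.

For (c) it suffices to treat finite sums $f=\sum_ia_i\xi_i$ with $\sum_i|a_i|^p=1$. Put $B_i=\{|a_i|\xi_i>R\}$ and $B=\bigcup_iB_i$. Direct integration gives $\Prob(B_i)=R^{-p}|a_i|^p$ and
\[
\E\big(a_i^2\xi_i^2\one_{B_i^c}\big)\le\frac p{2-p}R^{2-p}|a_i|^p,\qquad
\E\big(|a_i|\xi_i\one_{B_i}\big)=m_pR^{1-p}|a_i|^p.
\]
In particular $\Prob(B)\le\delta$. Let $f'=\sum_ia_i\xi_i\one_{B_i^c}$, $\beta=\E f'$ and $s=f-\beta\one$. By independence, $f'$ has variance at most $3R$, so $\|f'-\beta\one\|\le\sqrt{3R}$. Integrating over the events on which exactly one $B_i$ occurs gives $\|f-f'\|\ge(1-\delta)m_pR^{1-p}$. Since $f=f'$ off $B$, we obtain
\[
\int_{B^c}|s|\le\sqrt{3R},\qquad \|s\|\ge(1-\delta)m_pR^{1-p}-\sqrt{3R}.
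\]
The last expression tends to infinity as $p\downarrow1$. So (c) holds for all $N$ once $p$ is close enough to $1$.

For $i\ne j$, Jensen's inequality gives $\|g_i-g_j\|\ge\|g_i-\one\|=2\E(1-g_i)^+$. This tends to $2$ as $p\downarrow1$, because $g_i\to0$ in distribution. Fix $p$ such that (a) and (c) hold. Then (b) holds for large $N$ by the law of large numbers in $L_1$.
\end{proof}

For each $n$, apply the lemma with $\delta_n=2^{-n-2}$ and some $N_n\ge n$. Use these $N_n$ in Section~\ref{s:chain}. Denote the resulting variables by $g_\gamma$, $\gamma\in\Gamma_n$, and regard them as functions of the $n$-th coordinate of the product probability space $\Omega$. Put $V_n=\spn(\{\one\}\cup\{g_\gamma:\gamma\in\Gamma_n\})$. None of these choices depends on $M$.

Given $M$, put $x_*=\one$ and define recursively
\[
u_n=\begin{cases}x(c_n),&c_n\ne0,\\ \one,&c_n=0,\end{cases}
\qquad\qquad x_\gamma=g_\gamma u_n\quad(\gamma\in\Gamma_n).
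\]
These functions are nonnegative and have mean $1$, and $u_n$ depends only on the first $n-1$ coordinates. In particular $\|su_n\|=\|s\|$ for $s\in V_n$. Define
\[
F_a=\spn(\{\one\}\cup\{x_\gamma:|\gamma|\le a\})\quad(a\ge0),\qquad
X_M=\overline{\textstyle\bigcup_aF_a}\subset L_1(\Omega).
\]
Each $x_\gamma$ depends on $M$ only through $c_1,\dots,c_{|\gamma|}$. So $M\mapsto X_M$ is Borel by Lemma~\ref{code}.

\begin{lemma}\label{atoms}
Put $u_0=\one$ and $V_0=\spn\{\one\}$. Every $x\in F_a$ can be written as $x=\sum_{n=0}^as_nu_n$ with $s_n\in V_n$ and $\sum_n\|s_n\|\le2\|x\|$.
\end{lemma}

\begin{proof}
For $n\ge1$ we have $F_n=F_{n-1}+V_nu_n$ and $u_n\in F_{n-1}$. Apply Lemma~\ref{needle}(c) for $n=a,a-1,\dots,1$, each time absorbing the term $\beta u_n$ into $F_{n-1}$. This gives $x=\sum_{n=0}^as_nu_n$ and events $B_1,\dots,B_a$ such that $B_n$ depends only on the $n$-th coordinate and
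\[
\Prob(B_n)\le\delta_n,\qquad\int_{B_n}|s_n|\ge(1-\delta_n)\|s_n\|.
\]
Let $B_0=\Omega$ and $D_n=B_n\setminus\bigcup_{n<k\le a}B_k$. The sets $D_0,\dots,D_a$ are disjoint. By independence and $\sum_k\delta_k=1/4$,
\[
\int_{D_n}|s_nu_n|=\Big(\int_{B_n}|s_n|\Big)\prod_{n<k\le a}(1-\Prob(B_k))\ge\tfrac34\|s_n\|.
\]
Consequently
\[
\|x\|\ge\sum_n\int_{D_n}|x|\ge\sum_n\Big(\int_{D_n}|s_nu_n|-\int_{\Omega\setminus D_n}|s_nu_n|\Big)\ge\tfrac12\sum_n\|s_n\|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
(1) For $a\ge1$, let $P_a$ be the conditional expectation given the first $a$ coordinates. These operators satisfy the hypotheses of Lemma~\ref{upper}, and $P_aX_M=F_a$. Let $\{a_1<a_2<\cdots\}\in M$. Fix $r$, and let $v$ be the seminorm of that lemma.

Let $n\ge1$ and $s\in V_n$. The function $(s-\E s)u_n$ is fixed by $P_a$ for $a\ge n$ and annihilated by $P_a$ for $a<n$. Hence
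\[
v(su_n)\le\|(s-\E s)u_n\|+|\E s|\,v(u_n)\le9\|s\|.
\]
Also $v(\one)=1$. By Lemma~\ref{atoms} and density, $v(x)\le18\|x\|$ on $X_M$. Letting $r\to\infty$, with $P_{a_0}=0$ as before, we get
\[
\|x\|\le\sum_{k=1}^\infty\|(P_{a_k}-P_{a_{k-1}})x\|\le18\|x\|\qquad(x\in X_M).
\]
So $X_M$ embeds into the $\ell_1$-sum of the finite-dimensional spaces $F_{a_k}\subset L_1(\Omega)$. By approximation with simple functions, each of these embeds into $\ell_1$ with distortion at most $2$. Thus $X_M$ embeds into $\ell_1$.

(2) Let $M\notin\mathcal H$. Suppose that $E\subset c_0$ and that $U:X_M\to E^*$ satisfies $\|x\|\le\|Ux\|\le K\|x\|$. Put $y_\gamma=Ux_\gamma$, and extend $y_\gamma$ to $f_\gamma\in\ell_1$ with the same norm. We verify (G) with $\eta=1/10$, which contradicts Lemma~\ref{growth}.

Let $b$ be accepted and put $w=y(b)$. Choose $e\in E$ with $\|e\|\le1$ and $w(e)>\|w\|-1/24$. Choose $d$ such that $|e(k)|\le1/2$ for $k>d$. With $t_\gamma=\sum_{k>d}|f_\gamma(k)|$ we have
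\begin{equation}\label{tail}
\|y_\gamma\|\ge y_\gamma(e)+t_\gamma/2.
\end{equation}

Let $n$ tend to infinity through the indices with $c_n=b$. For these $n$ we have $Uu_n=w$. By Lemma~\ref{needle}(b), the average of $y_\gamma(e)$ over $\Gamma_n$ tends to $w(e)$.

By Lemma~\ref{needle}(a), the vectors $f_\gamma$, $\gamma\in\Gamma_n$, are $1$-separated. Those with $t_\gamma\le1/3$ therefore restrict to a $\frac13$-separated family in the ball of radius $K$ of $\ell_1^d$. So their number is bounded independently of $n$. Since $N_n\to\infty$, the lower limit of the average of $t_\gamma$ over $\Gamma_n$ is at least $1/3$. Averaging \eqref{tail} gives
\[
\liminf_n\ \max_{\gamma\in\Gamma_n}\|y_\gamma\|\ge\|w\|-\tfrac1{24}+\tfrac16=\|w\|+\tfrac18.
\]
This proves (G).

Finally, for every $Z$ as in the statement, (1) and (2) give $X_M\in\Sub(Z)$ if and only if $M\in\mathcal H$.
\end{proof}

\section{Iterating the quotient $X^{**}/X$}\label{s:D}

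Let $q_A:A^{**}\to\Sigma A$ be the quotient map. An operator $T:A\to B$ induces an operator $\Sigma T:\Sigma A\to\Sigma B$, defined by $(\Sigma T)q_A=q_BT^{**}$. The assignment $T\mapsto\Sigma T$ is linear, preserves compositions and identities, and satisfies $\|\Sigma T\|\le\|T\|$.

A space is an \emph{ultrasummand} if it is complemented in its bidual. Dual spaces are ultrasummands. So are finite direct sums and complemented subspaces of ultrasummands. If $A$ is an ultrasummand, then so is $\Sigma A$, since it is isomorphic to a complemented subspace of $A^{**}$.

Let $\II$ be the class of operators that factor through an ultrasummand. By the preceding remarks, $\II$ is an operator ideal, $T\in\II$ implies $\Sigma T\in\II$, and $\id_A\in\II$ if and only if $A$ is an ultrasummand.

We use one classical fact about $L=L_1(\mu)$: it is a projection band in the abstract $L$-space $L^{**}$ (see \cite[Example IV.1.1]{HWW}). Thus there is an operator $a_L:L^{**}\to L$ with
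\begin{equation}\label{Lsum}
a_LJ_L=\id_L,\qquad\|\zeta\|=\|a_L\zeta\|+\|q_L\zeta\|\quad(\zeta\in L^{**}).
\end{equation}
Moreover $\Sigma L$ is isometric to the complementary band. By Kakutani's theorem it is therefore isometric to some $L_1(\nu)$.

Given $i:A\to B$, call $\kappa:B\to\Sigma A$ a \emph{connecting map for $i$} if $\kappa=q_A\Phi$ for some $\Phi:B\to A^{**}$ with $\Phi i=J_A$. The sign in the next lemma is the usual anticommutation of connecting maps in homological algebra.

\begin{lemma}\label{sign}
If $\kappa$ is a connecting map for $i$, then $-\Sigma\kappa$ is a connecting map for $\Sigma i$.
\end{lemma}

\begin{proof}
Consider the two embeddings $\alpha=J_{A^{**}}$ and $\beta=(J_A)^{**}$ of $A^{**}$ into $A^{****}$. The operator $r=(J_{A^*})^*$ is a left inverse of both. So $\theta=(\alpha+\beta)r-\id$ satisfies $\theta\alpha=\beta$ and $\theta\beta=\alpha$. We also have
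\[
q_A^{**}\beta=0,\qquad q_A^{**}\alpha=J_{\Sigma A}q_A,\qquad
\Phi^{**}J_B=\alpha\Phi,\qquad\Phi^{**}i^{**}=\beta.
\]
It follows that $q_A^{**}\theta\Phi^{**}J_B=q_A^{**}\beta\Phi=0$. Hence $q_A^{**}\theta\Phi^{**}=\Phi'q_B$ for an operator $\Phi':\Sigma B\to(\Sigma A)^{**}$. Now
\[
\Phi'(\Sigma i)q_A=q_A^{**}\theta\Phi^{**}i^{**}=q_A^{**}\alpha=J_{\Sigma A}q_A,
\]
so $\Phi'\,\Sigma i=J_{\Sigma A}$. Finally, $q_{\Sigma A}q_A^{**}$ annihilates the ranges of both $\alpha$ and $\beta$. Therefore
\[
q_{\Sigma A}\Phi'q_B=-q_{\Sigma A}q_A^{**}\Phi^{**}=-q_{\Sigma A}\kappa^{**}=-(\Sigma\kappa)q_B.
\]
Thus $-\Sigma\kappa=q_{\Sigma A}\Phi'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
For $m\ge0$ put
\[
A_m=\Sigma^mX,\qquad B_m=\Sigma^mL_1(\mu),\qquad i_m=\Sigma^mi,\qquad\kappa_m=(-1)^m\Sigma^m(q_X\Phi).
\]
Each $B_m$ satisfies \eqref{Lsum}, and $\|\kappa_m\|\le\lambda$. By Lemma~\ref{sign}, $\kappa_m=q_{A_m}\Phi_m$ for some $\Phi_m:B_m\to A_m^{**}$ with $\Phi_mi_m=J_{A_m}$. We will need no estimate of $\|\Phi_m\|$.

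We construct operators $T_m$ on $A_m$ such that
\begin{gather}
T_m-m\,\id\in\II,\label{ideal}\\
\|T_mz\|+\lambda\|i_mz\|\le\lambda\|z\|\qquad(z\in A_m).\label{budget}
\end{gather}
Start with $T_0=0$. Suppose that $T_m$ is given, and write $q=q_{A_m}$ and $a=a_{B_m}$. The operator $\Phi_ma\,i_m^{**}-\id$ on $A_m^{**}$ vanishes on $J_{A_m}A_m$. So it equals $Dq$ for some $D:A_{m+1}\to A_m^{**}$. Define
\[
T_{m+1}=\Sigma T_m+\id+qD.
\]
Since $qD$ factors through a dual space, \eqref{ideal} holds for $m+1$. Moreover
\[
T_{m+1}q=qT_m^{**}+\kappa_ma\,i_m^{**},\qquad i_{m+1}q=q_{B_m}i_m^{**}.
\]
Inequality \eqref{budget} says that $(T_m,\lambda i_m):A_m\to A_m\oplus_1B_m$ has norm at most $\lambda$. The same is then true of its second adjoint. Using this and \eqref{Lsum}, we get for every $\zeta\in A_m^{**}$
\begin{align*}
\|T_{m+1}q\zeta\|+\lambda\|i_{m+1}q\zeta\|
&\le\|T_m^{**}\zeta\|+\lambda\|a\,i_m^{**}\zeta\|+\lambda\|q_{B_m}i_m^{**}\zeta\|\\
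&=\|T_m^{**}\zeta\|+\lambda\|i_m^{**}\zeta\|\le\lambda\|\zeta\|.
\end{align*}
Taking the infimum over all $\zeta$ with $q\zeta=z$ proves \eqref{budget} for $m+1$.

In particular $\|T_m\|\le\lambda$ for all $m$. If $m>\lambda$, then $T_m-m\,\id$ is invertible. It belongs to $\II$, so $\id_{A_m}\in\II$.
\end{proof}

Call a subspace $E\subset L_1$ \emph{locally complemented} if $J_E$ extends to an operator $L_1\to E^{**}$. The following form of Schanuel's lemma lets us replace $\Sigma E$ by the separable space $L_1/E$.

\begin{lemma}\label{shift}
Let $E\subset L_1$ be locally complemented and let $k\ge0$. If $\Sigma^{k+1}E$ is an ultrasummand, then so is $\Sigma^k(L_1/E)$.
\end{lemma}

\begin{proof}
Let $i:E\to L_1$ be the inclusion, $\pi:L_1\to L_1/E$ the quotient map, and $\Phi$ an extension of $J_E$. Write $a=a_{L_1}$, so that $a\,i^{**}J_E=i$. The operators $\id-a\,i^{**}\Phi$ and $q_E\Phi$ vanish on $E$, and $\pi a\,i^{**}$ vanishes on $J_EE$. Hence there are operators $R$, $\partial$, $\tau$ with
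\[
\id-a\,i^{**}\Phi=R\pi,\qquad q_E\Phi=\partial\pi,\qquad\pi a\,i^{**}=\tau q_E.
\]
Then $\pi=\tau\partial\pi+\pi R\pi$, so $\id_{L_1/E}=\tau\partial+\pi R$. The first summand factors through $\Sigma E$ and the second through $L_1$. Applying $\Sigma^k$ shows that the identity of $\Sigma^k(L_1/E)$ belongs to $\II$.
\end{proof}

\section{The isomorphism class of $\ell_1$ is Borel}\label{s:C}

By Souslin's theorem \cite[14.11]{Ke}, a set that is both analytic and coanalytic is Borel. So the main task is to describe $\CC$ by a coanalytic condition.

Let $\LL$ be the class of separable $\LL_1$-spaces, including the finite-dimensional spaces. We use the following published results.
\begin{enumerate}
\item[(F1)] A space $X$ is an $\LL_1$-space if and only if $X^*$ is injective, if and only if $X^{**}$ is isomorphic to a complemented subspace of some $L_1(\mu)$ \cite{LP,LR}.
\item[(F2)] The class $\LL$ is Borel \cite{GS}, \cite[Theorem B]{CDDK}.
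\item[(F3)] An infinite-dimensional complemented subspace of $L_1$ with the Radon--Nikod\'ym property is isomorphic to $\ell_1$ \cite{LS}.
\item[(F4)] If $S$ is standard Borel, $Y$ is Polish, and a Borel set $B\subset S\times Y$ has compact sections $B_s$, then its projection to $S$ is Borel \cite[28.8]{Ke}.
\end{enumerate}

\begin{lemma}\label{local}
\begin{enumerate}
\item[(a)] Every $X\in\LL$ is isomorphic to a locally complemented subspace of $L_1$.
\item[(b)] A subspace $E\subset L_1$ is locally complemented if and only if $L_1/E\in\LL$.
\item[(c)] A locally complemented subspace of $L_1$ that is an ultrasummand is complemented.
\end{enumerate}
\end{lemma}

\begin{proof}
These facts are standard.

(a) By (F1), $J_X$ factors through some $L_1(\mu)$. The image of $X$ there lies in a separable closed sublattice. Such a sublattice is isometric to a complemented subspace of $L_1$. So $J_X$ factors through $L_1$, which gives (a).

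(b) If $\Phi$ extends $J_E$, then $\Phi^*J_{E^*}$ is a right inverse of the restriction map $L_\infty\to E^*$. Conversely, a right inverse $\rho$ gives the extension $\rho^*J_{L_1}$. So $E$ is locally complemented exactly when $E^\perp=(L_1/E)^*$ is complemented in $L_\infty$. Since $L_\infty$ is injective, this holds exactly when $(L_1/E)^*$ is injective. Now apply (F1).

(c) Compose an extension of $J_E$ with a left inverse of $J_E$.
\end{proof}

\subsection*{A coanalytic lifting property}
Let $\SB(L_1)$ be the Effros Borel space of subspaces of $L_1$. The function $(E,f)\mapsto\operatorname{dist}(f,E)$ is Borel in $E$ and continuous in $f$, hence jointly Borel. By Lemma~\ref{code}, $E\mapsto L_1/E$ is a Borel map into $\SB$. So is $E\mapsto E$, through a fixed isometric embedding of $L_1$ into $C[0,1]$.

Let $\DD_n$ be the set of dyadic intervals of length $2^{-n}$ in $[0,1)$, and let $\DD=\bigcup_{n\ge0}\DD_n$. Write $I'$ and $I''$ for the two halves of $I\in\DD$. For an operator $T$ with domain $L_1$, put
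\[
\var(T)=\sup_n\sum_{I\in\DD_n}\|T\one_I\|.
\]
Let $\GG$ be the set of $E\in\SB(L_1)$ whose quotient map $\pi:L_1\to L_1/E$ has the following property.
\begin{quote}
For every $U:L_1\to L_1/E$ with $\|U\|\le1$ there is $C\in\N$ such that, for every $k\in\N$, some $V:L_1\to L_1$ satisfies
\[
\|V\|\le C,\qquad\sup_{I\in\DD}\|V\one_I\|_\infty<\infty,\qquad\var(\pi V-U)\le1/k.
\]
\end{quote}

\begin{lemma}\label{lift}
\begin{enumerate}
\item[(a)] The set $\GG$ is coanalytic.
\item[(b)] Every complemented subspace of $L_1$ belongs to $\GG$.
\item[(c)] If $E\in\GG$ and $L_1/E\in\CC$, then $E$ is complemented in $L_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Call $u=(u_I)\in(L_1)^{\DD}$ a \emph{code over $E$} if
\[
u_I-u_{I'}-u_{I''}\in E\quad\text{and}\quad\operatorname{dist}(u_I,E)\le|I|\qquad(I\in\DD).
\]
This is a Borel condition on $(E,u)$. The operators $U:L_1\to L_1/E$ of norm at most $1$ are exactly those given by $U\one_I=\pi u_I$ for a code $u$.

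For $C,m\in\N$, let $K_{C,m}$ be the set of $v\in(L_1)^{\DD}$ such that
\[
v_I=v_{I'}+v_{I''},\qquad\|v_I\|_1\le C|I|,\qquad\|v_I\|_\infty\le m\qquad(I\in\DD).
\]
Through $V\one_I=v_I$, its elements correspond to the operators with $\|V\|\le C$ and $\sup_I\|V\one_I\|_\infty\le m$. The set $\{f\in L_1:|f|\le m\}$ is compact and metrizable in the weak topology, and its weak and norm Borel sets coincide. So $K_{C,m}$ is compact and metrizable in the product of the weak topologies.

Consider the set of $(E,u,v)\in\SB(L_1)\times(L_1)^{\DD}\times K_{C,m}$ such that
\[
\sum_{I\in\DD_n}\operatorname{dist}(v_I-u_I,E)\le1/k\qquad\text{for all }n.
\]
This set is Borel. For fixed $(E,u)$ its section is compact, since $\operatorname{dist}(\cdot,E)$ is weakly lower semicontinuous. By (F4), its projection $B_{C,k,m}$ to the first two coordinates is Borel. Finally, $E\in\GG$ if and only if every code $u$ over $E$ satisfies
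\[
(E,u)\in\bigcup_C\bigcap_k\bigcup_mB_{C,k,m}.
\]
This is a coanalytic condition.

(b) If $E$ is complemented, then $U=\pi V_0$ for some operator $V_0$ on $L_1$. Take an integer $C\ge\max(1,\|V_0\|)$. The functions $\sum_{I\in\DD_n}|V_0\one_I|$ increase with $n$ and have integral at most $C$. So their supremum $g$ is integrable. Put $Vf=\one_{\{g\le m\}}V_0f$. Then $\|V\|\le C$ and $\|V\one_I\|_\infty\le m$ for all $I$. Also $\var(\pi V-U)\le\int_{\{g>m\}}g$, which tends to $0$ as $m\to\infty$.

(c) Choose $j:L_1/E\to L_1$ and $U:L_1\to L_1/E$ with $Uj=\id$ and $\|U\|\le1$. Choose $\varepsilon>0$ with $\varepsilon\|j\|<1$. Since $E\in\GG$, there are $C$ and operators $V_k$ with $\|V_k\|\le C$ such that $T_k=\pi V_k-U$ satisfies $\var(T_k)\le1/k$.

For fixed $k$, the functions $\sum_{I\in\DD_n}|I|^{-1}\|T_k\one_I\|\one_I$ form a uniformly bounded nonnegative submartingale. Its limit $w_k$ satisfies $\int w_k\le1/k$ and $\|T_k\one_I\|\le\int_Iw_k$ for all $I\in\DD$. By density of the dyadic step functions,
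\[
\|T_kf\|\le\int|f|\,w_k\qquad(f\in L_1).
\]
The sets $\{w_k\le\varepsilon\}$ cover $[0,1]$ up to a null set. Choose disjoint measurable sets $D_k\subset\{w_k\le\varepsilon\}$ with the same union, and put $Vf=\sum_kV_k(\one_{D_k}f)$. Then $\|V\|\le C$ and $\|\pi V-U\|\le\varepsilon$. Hence $\|\pi Vj-\id\|<1$, so $\pi Vj$ is invertible. Thus $\pi$ has a right inverse, and $E$ is complemented.
\end{proof}

\subsection*{Resolutions}
A \emph{resolution} of $X\in\SB$ is a finite sequence $E_0,\dots,E_k$ in $\SB(L_1)$ such that
\[
E_0\simeq X,\qquad L_1/E_j\in\LL\quad(j\le k),\qquad E_{j+1}\simeq L_1/E_j\quad(j<k).
\]
By Lemma~\ref{local}(b), all terms of a resolution are locally complemented.

\begin{proposition}\label{criterion}
A space $X\in\SB$ belongs to $\CC$ if and only if $X\in\LL$ and every term of every resolution of $X$ belongs to $\GG$.
\end{proposition}

\begin{proof}
Let $X\in\CC$. Then $X\in\LL$ by (F1), and $X$ is an ultrasummand. Let $E_0,\dots,E_k$ be a resolution of $X$. By Lemma~\ref{local}(c), $E_0$ is complemented, so $L_1/E_0\in\CC$. Repeating the argument shows that all $E_j$ are complemented. They belong to $\GG$ by Lemma~\ref{lift}(b).

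Conversely, suppose that $X$ satisfies the condition. By (F1) and Theorem~\ref{D}, $\Sigma^mX$ is an ultrasummand for some $m$. By Lemma~\ref{local}(a) and (b), $X$ has a resolution $E_0,\dots,E_m$. By Lemma~\ref{shift} and induction, $\Sigma^{m-j}E_j$ is an ultrasummand for each $j\le m$. In particular $E_m$ is an ultrasummand, so it is complemented in $L_1$ by Lemma~\ref{local}(c).

Now argue backwards. If $E_{j+1}$ is complemented, then $L_1/E_j\in\CC$. Since $E_j\in\GG$, Lemma~\ref{lift}(c) shows that $E_j$ is complemented. Hence $E_0$ is complemented, and $X\in\CC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
We have $X\in\CC$ if and only if $X\oplus_1Y\simeq L_1$ for some $Y\in\SB$. So $\CC$ is analytic.

By (F2) and the analyticity of isomorphism, the relation ``$E_0,\dots,E_k$ is a resolution of $X$'' is analytic for each $k$. By Lemma~\ref{lift}(a), the set of $X$ having a resolution with a term outside $\GG$ is therefore analytic. Proposition~\ref{criterion} and (F2) show that $\CC$ is coanalytic. By Souslin's theorem, $\CC$ is Borel.

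By (F3), $\Iso(\ell_1)$ consists exactly of the infinite-dimensional members of $\CC$ with the Radon--Nikod\'ym property. Being infinite-dimensional is a Borel condition. The Radon--Nikod\'ym property is coanalytic \cite{Bo}. Indeed, $X$ fails it exactly when some dyadic martingale with values in the unit ball of $X$ is not Cauchy in $L_1([0,1];X)$ \cite[Chapter V]{DU}, and this is an analytic condition. Thus the analytic set $\Iso(\ell_1)$ is also coanalytic, and hence Borel.
\end{proof}

\end{document}
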